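\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\K}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title{On the price of limited time and limited memory for betting
strategies in the portfolio game}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Mixtures of constant-proportion strategies are a basic tool of
game-theoretic probability, but they are expensive to compute and to
store. We determine what Skeptic loses when these resources are
limited. The setting is Cover's portfolio game with $d$ assets and $T$
rounds, whose case $d=2$ is the bounded forecasting game. For $T=d^C$,
$C>1$, the minimax regret is $(1/2+o(1))\,d\log(T/d)$. Assuming that
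either learning parity with noise or learning with errors is
$2^{k^\alpha}$-hard in dimension $k$ for some $\alpha>1/2$, we prove
that every polynomial-time strategy has worst-case regret at least
$(1-o(1))\,d\log(T/d)$. Cover's uniform mixture attains this value.
Hence efficiency exactly doubles the optimal regret, and no efficient
strategy matches the Dirichlet$(1/2)$ mixture. We also prove, with no
assumption, that limited memory costs almost nothing: the capital of
every mixture can be matched on every path, up to a factor $1-\eps$,
with a number of bits polynomial in $d$, $\log T$ and $1/\eps$.
\end{abstract}

\section{Introduction}

In the game-theoretic probability of Shafer and Vovk (2001), a limit
theorem is proved by exhibiting a betting strategy, so one can ask what
resources the strategy needs. Their strategy for the strong law of
large numbers is a mixture of infinitely many strategies, each of which
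bets a constant proportion of its capital. Kumon and Takemura (2005)
pointed out that such a mixture has to store the whole past. They
replaced it by a strategy based on the running average, also in higher
dimension. Their strategy weakly forces the same law, but its capital
can be far smaller than that of a mixture. This leaves the general
question of how much capital Skeptic must give up when his time or his
memory is limited.

The standard setting for this question is the portfolio game of Cover
(1991), with $d$ assets and $T$ rounds. Performance is measured by the
regret, which is the logarithm of the ratio of the capital of the best
constant-proportion strategy to Skeptic's capital. The uniform mixture
has regret about $d\log(T/d)$. The Dirichlet$(1/2)$ mixture of Cover and
Ordentlich (1996) halves this, and no strategy does essentially better
(Ordentlich and Cover (1998)). Kalai and Vempala (2002) implemented the
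uniform mixture in polynomial time by sampling from log-concave
densities. Their method does not apply to the Dirichlet$(1/2)$ density,
which is not log-concave.

The search for a strategy that is both efficient and optimal has
continued since then; see Luo, Wei and Zheng (2018) and van Erven et al.\
(2020). Zimmert, Agarwal and Kale (2022) obtained regret $O(d^2\log^2T)$
with memory and time per round polynomial in $d$ and $\log T$.
J\'ez\'equel, Ostrovskii and Gaillard (2022) obtained regret
$O(d\log(T+d))$ much faster than Kalai and Vempala, with a larger
constant and with memory linear in $T$. We know of no polynomial-time
strategy that improves on the leading term of the uniform mixture, and
of no earlier result that separates polynomial-time strategies from
unrestricted ones in this game.

We prove that, under a standard cryptographic assumption, the uniform
mixture is asymptotically optimal among all polynomial-time strategies.
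There is a single random market on which the Dirichlet$(1/2)$ mixture
outgrows every such strategy by a factor of nearly $(T/d)^{d/2}$. For
memory the answer is the opposite. One summary of the past, of size
polynomial in $d$ and $\log T$, suffices to match every mixture on every
path up to a factor as close to one as we wish.

Several ideas are borrowed. The use of encryption for lower bounds in
learning goes back to Kearns and Valiant (1994). Daniely (2016) replaced
a parity by a polynomial of low degree which is correct on typical
inputs, and Tiegel (2023) used a related device for lattice problems;
see also Alman and Williams (2015). The information-theoretic step of our
proof follows Rissanen (1984). What we add is a one-sided form of the
polynomial approximation, which fits the nonnegativity of portfolios,
and a market that makes Skeptic pay for the same asset on many scales.
The memory bound uses a determinant argument familiar from online row
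sampling (Cohen, Musco and Pachocki (2016)), and it restarts after
periods of negative regret, as do Luo, Wei and Zheng (2018) and Zimmert,
Agarwal and Kale (2022).

Section \ref{sec:game} sets up the game, states the hardness assumption
and explains the idea of the lower bound. Section \ref{sec:time} proves
the result on time, and Section \ref{sec:memory} the result on memory.
The Appendix derives the classical regret bounds in the form used here.

\section{The portfolio game and its mixture strategies}
\label{sec:game}

Let $\Delta=\{u\in[0,\infty)^d \mid \sum_i u_i=1\}$ and
$\one=(1,\dots,1)$. We study the following game.

\medskip
\noindent
\textsc{Portfolio Game}\\
\textbf{Protocol:}\\
\hspace*{1em}$\K_0:=1$.\\
\hspace*{1em}FOR $n=1,\dots,T$:\\
\hspace*{3em}Skeptic announces $w_n\in\Delta$.\\
\hspace*{3em}Reality announces $x_n\in[0,\infty)^d\setminus\{0\}$.\\
\hspace*{3em}$\K_n:=\K_{n-1}\,(w_n\cdot x_n)$.\\
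\hspace*{1em}END FOR

\medskip
\noindent
For $u\in\Delta$ and a probability distribution $\pi$ on $\Delta$ put
\[
\K_n^u=\prod_{i=1}^n u\cdot x_i,\qquad
\K_n^\pi=\int \K_n^u\,\pi(du),\qquad
R_T=\max_{u\in\Delta}\log\frac{\K_T^u}{\K_T}.
\]
These are the capital of a constant-proportion strategy, the capital of
a mixture strategy, and Skeptic's regret. Ratios of capitals do not
change when $x_n$ is multiplied by a positive number.

The bounded forecasting game is the case $d=2$. Indeed the move
$(1+x,1-x)$, $|x|\le1$, multiplies the capital of the portfolio
$((1+\epsilon)/2,(1-\epsilon)/2)$ by $1+\epsilon x$. In the same way the
general game is the bounded linear protocol whose move space is a
simplex with the origin in its interior.

Fix $\sigma>0$ and let $T\ge d$. On every path the mixture with the
Dirichlet$(\sigma,\dots,\sigma)$ distribution satisfies
\begin{equation}
\label{eq:dirichlet}
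R_T\le \max(\sigma,1/2)\,d\log(T/d)+O(d+\log T),
\end{equation}
and no strategy has a worst-case coefficient below $1/2$ (see the
Appendix). The uniform mixture is the case $\sigma=1$.

A \emph{polynomial-time strategy} is a randomized algorithm which is
given $d$ and $T$, reads rational moves of Reality one at a time,
announces rational portfolios, and runs in time polynomial in $d$, $T$
and the length of its input. Kalai and Vempala (2002) gave such a
strategy whose capital, on any fixed path, is at least $1-\eps$ times
that of the uniform mixture with probability at least $1-\eta$. Its
running time is also polynomial in $1/\eps$ and $\log(1/\eta)$. Thus the
coefficient $1$ is attained in polynomial time.

We now state the hardness assumption. For each $k$ let $q$ be an integer
with $2\le q\le k^{O(1)}$. Let $\chi$ be a distribution on the integers
with $\chi([-q/10,q/10])\ge 1/2+c_0$, where $c_0>0$ does not depend on
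$k$. A \emph{sample} with key $s\in\mathbb{Z}_q^k$ is a pair
$(a,\ a\cdot s+e \bmod q)$, where $a$ is uniform on $\mathbb{Z}_q^k$ and
the error $e$ is drawn independently from $\chi$.

\begin{assumption}
\label{as:hard}
For some such $q=q(k)$, $\chi=\chi(k)$ and some $\alpha\in(1/2,1)$ the
following holds. For every sequence of probabilistic Boolean circuits of
size at most $2^{k^\alpha}$, the probability of accepting independent
samples with a common uniformly random key, and the probability of
accepting independent uniform elements of $\mathbb{Z}_q^{k+1}$, differ by
$o(1)$ as $k\to\infty$.
\end{assumption}

It is enough that one choice of parameters be hard. For $q=2$ the
problem is learning parity with constant noise. The best known attack on
it takes time $2^{O(k/\log k)}$ (Blum, Kalai and Wasserman (2003)), and
hardness with an exponent above $1/2$ is assumed, for example, by Yu et
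al.\ (2019). For larger $q$ and Gaussian $\chi$ the problem is learning
with errors, whose hardness Regev (2009) derived from the worst-case
quantum hardness of lattice problems.

Here is the idea of the lower bound, stated informally. Let asset $j$ pay
only on an outcome $j$ whose probability is of order $\rho$. In $T$ draws
this probability is determined to within $\sqrt{\rho/T}$, and learning it
costs Skeptic $\frac12\log(T\rho)$. Suppose that for nearly all $j$ the
probability is reproduced exactly by a hidden combination of a few other
assets. Then the best portfolio needs none of asset $j$, and Reality can
use this asset again on the scale $\rho'=\sqrt{\rho/T}$, which is too fine
to disturb the first stage. We have $T\rho'=\sqrt{T\rho}$. Starting from
$\rho=1/d$, the costs per asset add up to
\[
\Bigl(\frac12+\frac14+\frac18+\cdots\Bigr)\log\frac Td=\log\frac Td .
\]
An unrestricted Skeptic avoids these costs by finding the hidden
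combination. We shall make that as hard as breaking a cipher.

\section{Optimality of the uniform mixture in polynomial time}
\label{sec:time}

Our main result is the following.

\begin{theorem}
\label{thm:time}
Suppose that Assumption \ref{as:hard} holds. Fix $\eps>0$, $\beta>0$ and
$1<\gamma<2\alpha$, and let $T=T(d)$ satisfy
\begin{equation}
\label{eq:range}
d^{1+\beta}\le T\le\exp\bigl((\log d)^\gamma\bigr)
\end{equation}
for all large $d$. There are probability distributions on Reality's paths
$x_1\dots x_T$, one for each $d$, under which every polynomial-time
strategy satisfies
\[
P\bigl(R_T\ge(1-\eps)\,d\log(T/d)\bigr)\to1\qquad(d\to\infty).
\]
\end{theorem}

The range (\ref{eq:range}) contains $T=\lceil d^C\rceil$ for every $C>1$.
Throughout this range the optimal coefficient of $d\log(T/d)$ is
therefore $1$ in polynomial time and $1/2$ without restriction. Taking $T$
at the upper end shows that no polynomial-time strategy has a regret
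bound $c\,d\log T+O(d\log d)$ with $c<1$. Moreover, by
(\ref{eq:dirichlet}), no Dirichlet mixture with $\sigma<1$ can be matched
in polynomial time, even up to a factor $(T/d)^{o(d)}$. These are exactly
the values of $\sigma$ for which the density is not log-concave.

The proof occupies the remainder of the section. We first construct a
cipher whose decryption is usually a real inner product. Then we build
the market, exhibit a good constant portfolio, and bound the capital of
an efficient Skeptic. Write $\Theta=\{i2^{-k}\mid i=0,\dots,2^k-1\}$.

\begin{lemma}
\label{lem:cipher}
For large $k$ there are positive integers $N,H$ with
$\log(NH)\le\sqrt k(\log k)^{O(1)}$, a randomized encryption $c$ of
messages $\theta\in\Theta$ under keys $s$, and rational vectors
$\phi(c)\in[0,1]^N$ and $\psi(s)\in[-H,H]^N$ with the following
properties.
\begin{enumerate}
\item[(a)] The ciphertext $c$ consists of $k^{O(1)}$ fresh samples with
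key $s$, whose last coordinates are shifted by amounts that depend only
on $\theta$.
\item[(b)] $P(\psi(s)\cdot\phi(c)\ne\theta)=o(1)$, uniformly in $s$ and
$\theta$.
\item[(c)] $P(\psi(s)\cdot\phi(c)>\theta)\le k2^{-k}$ for all $s$ and
$\theta$.
\item[(d)] In time $\exp(\sqrt k(\log k)^{O(1)})$ one can compute
$\phi(c)$ from $c$, and $\psi(s)\cdot\phi(c)$ from $s$ and $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $s$. First consider a bit $m$ and one shifted sample $(a,y)$, where
\[
y=a\cdot s+e+m\lfloor q/2\rfloor \bmod q .
\]
Let $b=\lceil\log_2(20k)\rceil$. For $\nu\le b$ let $t_\nu$ be the number
of indices $i$ for which the $\nu$-th binary digit of the fractional part
of $a_is_i/q$ equals $1$. Modulo $1$, the sum $\sum_\nu2^{-\nu}t_\nu$ is
within $k2^{-b}\le1/20$ of $a\cdot s/q$. Put $D(y,t)=0$ if
$y/q-\sum_\nu2^{-\nu}t_\nu$ is within $3/20$ of an integer, and
$D(y,t)=1$ otherwise. Since $1/3\le\lfloor q/2\rfloor/q\le1/2$,
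\begin{equation}
\label{eq:decode}
D(y,t)=m\qquad\text{whenever } |e|\le q/10 .
\end{equation}

Each $t_\nu$ is a sum of $k$ independent bits. Let $I_\nu$ be the set of
integers within $\sqrt k\log k$ of its mean, and call the sample
\emph{typical} if $t_\nu\in I_\nu$ for all $\nu$. By Hoeffding's
inequality a sample is atypical with probability at most
$2b\exp(-2\log^2k)$.

We use polynomials in the indicator variables $1\{a_i=z\}$ and $1\{y=z\}$,
$z\in\mathbb{Z}_q$, of the shifted samples. The \emph{weight} of a
polynomial is the sum of the absolute values of its coefficients. Weight
is subadditive and submultiplicative, and it bounds the values of the
polynomial on $\{0,1\}$-valued arguments. Call a polynomial \emph{small}
if its degree and the logarithm of its weight are at most
$\sqrt k(\log k)^{O(1)}$, uniformly in $s$. Each $t_\nu$ is a linear form
of weight at most $kq$. Define
\begin{align*}
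\tilde D&=\sum_{z\in\mathbb{Z}_q}\ \sum_{i\in I_1\times\dots\times I_b}
D(z,i)\,1\{y=z\}\prod_{\nu=1}^b\ \prod_{j\in I_\nu\setminus\{i_\nu\}}
\frac{t_\nu-j}{i_\nu-j},\\
V&=\sum_{\nu=1}^b\ \prod_{j\in I_\nu}(t_\nu-j)^2 .
\end{align*}
Each sum has at most $\exp(O(\log^2k))$ terms, and each term is a product
of $O(\sqrt k\log^2k)$ affine forms of weight $k^{O(1)}$. Hence
$\tilde D$ and $V$ are small. On a typical sample $\tilde D=D(y,t)$ and
$V=0$. On an atypical sample $V\ge1$.

Let $r$ be the least odd integer exceeding $\log^2k$. We encrypt the bit
$m$ by $k$ groups of $r$ shifted samples. The majority of $r$ bits is a sum
of at most $2^r$ products of $r$ factors, each factor being a bit or one
minus a bit. Substituting the polynomials $\tilde D$ of group $g$ in this
expression gives a small polynomial $Z_g$. Let
$\Lambda\le\exp(\sqrt k(\log k)^{O(1)})$ be an integer which bounds the
weight of $Z_1$ for all $s$, and put
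\[
F=Z_1-\sum_{g=1}^k(Z_g-Z_1)^2-\Lambda\sum V ,
\]
where the last sum runs over all $kr$ samples. Then $F$ is small. If some
sample is atypical, then $F\le Z_1-\Lambda\le0$. If all samples are
typical, then every $Z_g$ is $0$ or $1$. In that case $F$ is their common
value if they all agree, and $F\le0$ otherwise.

Call a group \emph{bad} if a majority of its errors have $|e|>q/10$. The
groups are bad independently, each with probability at most
$\exp(-2c_0^2r)\le1/2$. If $F>m$, then all samples are typical and all
$Z_g$ differ from $m$, so all groups are bad by (\ref{eq:decode}). If all
samples are typical and no group is bad, then $F=m$. Therefore
\begin{equation}
\label{eq:bit}
P(F>m)\le2^{-k},\qquad P(F\ne m)=o(1/k).
\end{equation}

Finally we encrypt $\theta=\sum_{l=1}^k2^{-l}m_l$ digit by digit, obtaining
$c=(c_1,\dots,c_k)$. List all monomials in the $k^{O(1)}$ variables of $F$
up to the uniform bound on its degree, and let $N$ be their number. Let
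$\psi(s)$ be the vector of coefficients of $F$, and let $H$ be a uniform
integer bound on its weight. Let $\phi(c)$ be the sum over $l$ of $2^{-l}$
times the vector of values of the monomials at $c_l$. Then
$\psi(s)\cdot\phi(c)=\sum_l2^{-l}F(c_l)$, so (b) and (c) follow from
(\ref{eq:bit}). Properties (a) and (d) hold by construction.
\end{proof}

We now describe the market. Fix an integer $L\ge1$ with $2^{-L}<\eps$ and a
number $\kappa$ with $\gamma/\alpha<\kappa<2$. Put
$k=\lceil(\log d)^\kappa\rceil$ and $G=NH$. By (\ref{eq:range}),
\begin{equation}
\label{eq:sizes}
\log(kG)=o(\log d),\qquad \log(T/d)\ge\beta\log d,\qquad
\log T=o(k^\alpha).
\end{equation}
There will be $L$ stages of $\tau=\lfloor T/L\rfloor$ rounds each. In any
remaining rounds Reality plays $\one$. The scales of the stages are given
by
\[
\lambda_1=\Bigl\lfloor\frac{\tau}{8dG^2}\Bigr\rfloor,\qquad
\lambda_{\ell+1}=\Bigl\lfloor\frac{\sqrt{\lambda_\ell}}{G}\Bigr\rfloor,
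\qquad \rho_\ell=\frac{G\lambda_\ell}{\tau}.
\]
For $\ell\le L+1$, (\ref{eq:sizes}) gives
\begin{equation}
\label{eq:lambda}
\log\lambda_\ell=(2^{1-\ell}+o(1))\log(T/d),
\end{equation}
and for large $d$ and $\ell\le L$ we have
\begin{equation}
\label{eq:rho}
dG\rho_1\le\frac18,\qquad \rho_{\ell+1}\le\frac{\rho_\ell}2,\qquad
\rho_{\ell+1}^2\le\frac{\rho_\ell}{G\tau}.
\end{equation}

We divide the assets into $2NL$ \emph{key assets} $(\ell,i,\pm)$, with
$\ell\le L$ and $i\le N$, one \emph{reserve asset}, and $d-2NL-1$
\emph{slack assets}. Let $J_1=\{1,\dots,d-2NL-1\}$ index the slack assets.
For $\ell=1,\dots,L$ in turn, Reality draws a uniform key $s_\ell$. For
each $j\in J_\ell$ she draws a uniform message $\theta_{\ell j}\in\Theta$
and an encryption $c_{\ell j}$ of it under $s_\ell$. All draws use fresh
randomness. She sets
\[
\delta_{\ell j}=\theta_{\ell j}-\psi(s_\ell)\cdot\phi(c_{\ell j}),\qquad
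J_{\ell+1}=\{j\in J_\ell\mid\delta_{\ell j}=0\}.
\]
By Lemma \ref{lem:cipher}(b), (c), Markov's inequality and
(\ref{eq:sizes}), the following holds with probability tending to one:
\begin{equation}
\label{eq:good}
\text{all }\delta_{\ell j}\ge0,\qquad |J_{L+1}|\ge(1-o(1))\,d .
\end{equation}

The possible \emph{outcomes} in stage $\ell$ are $0$ and the elements of
$J_\ell$. For $j\in J_\ell$ let $x^\ell(j)$ be the vector with entry $1$ at
the slack asset $j$, entries
\[
\frac{1\pm\phi_i(c_{\ell j})}{2d}\quad\text{at the key assets }(\ell,i,\pm),
\]
and zeros elsewhere. Define $x^\ell(0)$ by
\begin{equation}
\label{eq:sumone}
x^\ell(0)+\sum_{j\in J_\ell}x^\ell(j)=\one .
\end{equation}
This vector is nonnegative, and its reserve entry is $1$. In each round of
stage $\ell$ Reality independently draws an outcome $j$ and plays
$x^\ell(j)$. The probabilities of the outcomes are
\[
p_j=\rho_\ell(G+\theta_{\ell j})\quad(j\in J_\ell),\qquad
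p_0=1-\sum_{j\in J_\ell}p_j\ge\frac34 .
\]
This completes the definition of the market, which does not depend on
Skeptic's strategy. Let $P_\ell$ be the product of the probabilities $p_j$
of the $\tau$ outcomes drawn in stage $\ell$. The next lemma shows that one
constant portfolio earns almost $P_\ell$ in all stages at once.

\begin{lemma}
\label{lem:portfolio}
With probability tending to one,
$\max_{u\in\Delta}\K_T^u\ge e^{-6Ld}\prod_{\ell=1}^LP_\ell$.
\end{lemma}

\begin{proof}
Condition on all keys, messages and ciphertexts, and assume
(\ref{eq:good}). Then $0\le\delta_{\ell j}\le1+G\le2G$. Define
\[
u_{(\ell,i,\pm)}=d\rho_\ell\bigl(H\pm\psi_i(s_\ell)\bigr),\qquad
u_j=\begin{cases}
\rho_\ell\delta_{\ell j}&\text{if } j\in J_\ell\setminus J_{\ell+1},\ \ell\le L,\\
0&\text{if } j\in J_{L+1}.
\end{cases}
\]
These numbers are nonnegative. By (\ref{eq:rho}) their sum is at most
$2dG\sum_\ell\rho_\ell+2dG\rho_1\le3/4$. We put the remaining mass on the
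reserve asset.

Fix $\ell$ and let $p'_j=u\cdot x^\ell(j)$. By (\ref{eq:sumone}), $p'$ is a
probability vector. For $j\in J_\ell$,
\[
p'_j=u_j+\rho_\ell\bigl(G+\psi(s_\ell)\cdot\phi(c_{\ell j})\bigr)
=p_j+u_j-\rho_\ell\delta_{\ell j}.
\]
If $j\notin J_{\ell+1}$, this equals $p_j$. If $j\in J_{\ell+1}$, then
$\delta_{\ell j}=0$ and $0\le u_j\le2G\rho_{\ell+1}$. In both cases
$0\le p'_j-p_j\le2G\rho_{\ell+1}$. In particular $p'_j\ge G\rho_\ell$ and
$p'_0\ge1/2$. By (\ref{eq:rho}), summing over all outcomes including $0$,
\[
\sum_j\frac{p_j^2}{p'_j}=1+\sum_j\frac{(p_j-p'_j)^2}{p'_j}
\le1+\frac{4dG\rho_{\ell+1}^2}{\rho_\ell}+8d^2G^2\rho_{\ell+1}^2
\le1+\frac{5d}{\tau}.
\]
Let $U_\ell$ be the factor by which $\K^u$ changes in stage $\ell$. The
conditional expectation of $P_\ell/U_\ell$ is at most
$(1+5d/\tau)^\tau\le e^{5d}$. Hence $U_\ell\ge e^{-6d}P_\ell$ except with
conditional probability $e^{-d}$. A union bound over $\ell$ finishes the
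proof.
\end{proof}

Now fix a polynomial-time strategy, and let $Q_\ell$ be the product of
$w_n\cdot x_n$ over the rounds of stage $\ell$.

\begin{lemma}
\label{lem:skeptic}
For each $\ell\le L$ the probability of the event
\begin{equation}
\label{eq:event}
Q_\ell\ge k\Bigl(\frac{100k}{\lambda_\ell}\Bigr)^{|J_\ell|/2}P_\ell
\end{equation}
tends to zero.
\end{lemma}

\begin{proof}
We drop the index $\ell$ from $J$, $\lambda$, $\rho$ and $\theta$. Consider
first a modified experiment. It stops at the end of stage $\ell$, and the
samples used for the ciphertexts of that stage are replaced by independent
uniform elements of $\mathbb{Z}_q^{k+1}$. By Lemma \ref{lem:cipher}(a)
these ciphertexts are then independent of the messages.

Condition on the earlier stages, on the ciphertexts of stage $\ell$, and on
all random bits of the strategy. If $J$ is empty, then $Q_\ell=P_\ell=1$
and (\ref{eq:event}) fails, so assume that it is not. The vector $\theta$ is
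uniform on $\Theta^J$. Let $\omega$ be the sequence of outcomes of the stage
and $P_\theta(\omega)$ its probability given $\theta$, so that
$P_\ell=P_\theta(\omega)$. The factor $Q_\ell$ is a function $Q(\omega)$
which does not depend on $\theta$. Summing over the last outcome, then the
previous one, and so on, we get $\sum_\omega Q(\omega)=1$ from
(\ref{eq:sumone}).

Let $n_j$ be the number of occurrences of $j$ in $\omega$, and put
$\hat\theta_j=n_j/(\tau\rho)-G$. Given $\theta$, this has mean $\theta_j$
and variance at most $2G/(\tau\rho)=2/\lambda$. So with probability at least
$1-1/k$ the vector $\theta$ lies in
\[
\mathcal{B}(\omega)=\Bigl\{\theta'\in\Theta^J \Bigm|
\sum_{j\in J}(\theta'_j-\hat\theta_j)^2\le\frac{2k|J|}{\lambda}\Bigr\}.
\]
For every $\omega$,
\begin{align*}
\frac{|\mathcal{B}(\omega)|}{|\Theta^J|}
&\le e^{|J|}\prod_{j\in J}\Bigl(2^{-k}\sum_{z\in\Theta}
e^{-\lambda(z-\hat\theta_j)^2/(2k)}\Bigr)\\
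&\le e^{|J|}\Bigl(\sqrt{2\pi k/\lambda}+2^{-k}\Bigr)^{|J|}
\le\Bigl(\frac{100k}{\lambda}\Bigr)^{|J|/2}=:f .
\end{align*}
Here we compared the sum with an integral and used $\lambda\le T\le2^k$.
The probability that $\theta\in\mathcal{B}(\omega)$ and (\ref{eq:event})
holds is therefore at most
\[
\sum_\omega\frac1{|\Theta^J|}\sum_{\theta\in\mathcal{B}(\omega)}
\frac{Q(\omega)}{kf}\le\frac1k .
\]
Thus (\ref{eq:event}) has probability at most $2/k$ in the modified
experiment.

We return to the true market. Consider a circuit which receives a list of
elements of $\mathbb{Z}_q^{k+1}$. It generates stages $1,\dots,\ell-1$ with
keys of its own, and so it knows $J_\ell$. It draws the messages of stage
$\ell$ and forms their ciphertexts by shifting the elements of its list. It
then draws the outcomes, runs the strategy to the end of stage $\ell$, and
accepts if (\ref{eq:event}) holds. After squaring, this test compares two
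rational numbers. The circuit needs neither $s_\ell$ nor $J_{\ell+1}$.

Every entry of a move has $O(k+\log d)$ bits. By Lemma
\ref{lem:cipher}(d) and (\ref{eq:sizes}), the circuit has size
$T^{O(1)}\le2^{k^\alpha}$ for large $d$. Within this size all the finite
distributions involved can be sampled from fair bits with total variation
error $o(1)$. On samples with a uniform key the circuit reproduces the true
market, and on uniform input it reproduces the modified experiment. If
(\ref{eq:event}) had probability bounded away from zero for infinitely many
$d$, we could choose such values of $d$ with distinct $k$. The corresponding
circuits would contradict Assumption \ref{as:hard}.
\end{proof}

We combine the last two lemmas with (\ref{eq:sizes}), (\ref{eq:lambda}) and
(\ref{eq:good}). With probability tending to one,
\begin{align*}
R_T&\ge\sum_{\ell=1}^L\Bigl(\log\frac{P_\ell}{Q_\ell}-6d\Bigr)
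\ge\sum_{\ell=1}^L\Bigl(\frac{|J_\ell|}2\log\frac{\lambda_\ell}{100k}
-\log k-6d\Bigr)\\
&=\bigl(1-2^{-L}-o(1)\bigr)\,d\log(T/d).
\end{align*}
Since $2^{-L}<\eps$, Theorem \ref{thm:time} follows.

\begin{remark}
By (\ref{eq:sumone}) each asset in our market is a probability forecast for
the outcome. Lemma \ref{lem:skeptic} uses only that Skeptic's factors are
nonnegative and sum to one over the outcomes. So the theorem also holds for
a forecaster who sees the $d$ forecasts in advance, may announce any
distribution, and competes under logarithmic loss with their best convex
combination.
\end{remark}

\begin{remark}
Some unproved assumption is unavoidable at present. The expansion in the
Appendix computes the moves of the Dirichlet$(1/2)$ mixture in polynomial
space, so an unconditional proof of Theorem \ref{thm:time} would separate
{\rm P} from {\rm PSPACE}. We make no claim for horizons outside
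(\ref{eq:range}).
\end{remark}

\section{Matching every mixture with small memory}
\label{sec:memory}

We turn to memory. A \emph{summary} is a string of bits which has a fixed
initial value and is updated after each round as a function of its previous
value and Reality's move. Nothing else is carried from one round to the
next. The horizon $T$ is known, and computation within a round is not
restricted. No hardness assumption is used in this section.

\begin{theorem}
\label{thm:memory}
Let $d,T\ge2$ and $0<\eps<1$. There is a summary of
$O(\eps^{-2}d^6\log^6(dT/\eps))$ bits with the following property. For every
probability distribution $\pi$ on $\Delta$ there is a strategy, whose move
is a function of the current summary, such that on every path
\[
\K_n\ge(1-\eps)\,\K_n^\pi,\qquad n=1,\dots,T.
\]
\end{theorem}

For $d=2$ this covers all the mixtures in the Appendix of Kumon and Takemura
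(2005). For general $d$ it shows that the minimax coefficient $1/2$ is
attained with memory polylogarithmic in $T$. By Theorem \ref{thm:time} one
cannot also ask for polynomial time, unless Assumption \ref{as:hard} is
false.

The proof compares all portfolios with a reference strategy. For portfolios
whose returns stay close to those of the reference, the past can be
compressed. The reference will be chosen so that all other portfolios earn
much less than it does.

Let $0<\zeta\le1$, and let $y_1,y_2,\dots$ be at most $T$ vectors with
entries in $[-1,dT]\cap\zeta\mathbb{Z}$. For $u\in\Delta$ and $0<t\le1$ put
\[
r_i(u)=y_i\cdot u,\quad S_n(u)=\sum_{i\le n}\min(r_i(u)^2,1),\quad
\Pi_n^t(u)=\prod_{i\le n}(1+t\,r_i(u)).
\]
For $r\ge-1$ we have $1+r=(1+r/2)^2(1-r^2/(2+r)^2)$ and
$|r|/(2+r)\ge\min(|r|,1)/3$. Applying this to $t\,r_i(u)$ gives
\begin{equation}
\label{eq:half}
\Pi_n^t\le(\Pi_n^{t/2})^2\exp(-t^2S_n/9).
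\end{equation}

\begin{lemma}
\label{lem:summary}
Let $B\ge1$ and $0<\eta\le1/2$. The sequence $(y_n)$ has a summary of
$O(B^2\eta^{-2}d^2\log^2(dT/\zeta))$ bits whose value at time $n$ determines
Borel functions $W_n^t\ge0$ on $\Delta$, $0<t\le1$, such that $W_0^t=1$ and
\[
W_n^t\le(1+t\,r_n)W_{n-1}^t\ \text{ on }\Delta,\qquad
W_n^t\ge e^{-2\eta B}\,\Pi_n^t\ \text{ on }\{S_n\le B\}.
\]
\end{lemma}

\begin{proof}
The sets $C_n=\{S_n\le B\}$ decrease. Call round $n$ \emph{ordinary} if
$|r_n|\le\eta$ on $C_{n-1}$, and \emph{exceptional} otherwise. We store the
vectors $y_i$ of the exceptional rounds, and the sums of $y_i$ and of
$y_iy_i^\top$ over the ordinary rounds. These determine the function
\[
\sum_{i\le n\ \mathrm{exceptional}}\min(r_i^2,1)
+\sum_{i\le n\ \mathrm{ordinary}}r_i^2 .
\]
It is at least $S_n$, and it equals $S_n$ on $C_n$. So it determines $C_n$,
and the summary can be updated.

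Let $h(r)=\exp(r-(1/2+\eta)r^2)$. For $|r|\le\eta$ we have
$|\log(1+r)-r+r^2/2|\le\eta r^2$, and hence
$e^{-2\eta r^2}(1+r)\le h(r)\le1+r$. The functions
\[
W_n^t=1_{C_n}\prod_{i\le n\ \mathrm{exceptional}}(1+t\,r_i)
\prod_{i\le n\ \mathrm{ordinary}}h(t\,r_i)
\]
are determined by the summary and satisfy the stated inequalities.

It remains to count the exceptional rounds. For each such round $n$ choose
$u_n\in C_{n-1}$ with $|y_n\cdot u_n|>\eta$. At most $B$ rounds $i<n$ have
$|y_i\cdot u_n|\ge1$. We can therefore color the exceptional rounds, in
order, with at most $B+1$ colors so that no such $i$ has the color of $n$.
Let $A=I+\sum y_iy_i^\top$, summed over the earlier rounds with the color of
$n$. Then $u_n^\top Au_n\le B+1$, and the Cauchy--Schwarz inequality gives
\[
\frac{\det(A+y_ny_n^\top)}{\det A}=1+y_n^\top A^{-1}y_n\ge1+\frac{\eta^2}{B+1}.
\]
All these determinants lie between $1$ and $(1+d^2T^3)^d$. So each color is
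used $O(B\eta^{-2}d\log(dT))$ times. Each stored vector takes
$O(d\log(dT/\zeta))$ bits, and the two sums take $O(d^2\log(dT/\zeta))$ bits.
\end{proof}

We now construct the reference strategy. Let $\zeta=1/\lceil4T/\eps\rceil$.
Given a point $b_n\in\Delta$, to be specified below, put
\[
z_n=\Bigl(1-\frac1T\Bigr)b_n+\frac{\one}{dT},\qquad
g_n=\frac{x_n}{z_n\cdot x_n}.
\]
Let $y_n$ be $g_n-\one$ with each entry rounded up to a multiple of $\zeta$.
Its entries lie in $[-1,dT]$, and
\begin{equation}
\label{eq:round}
g_n\cdot u\le1+r_n(u)\le g_n\cdot u+\zeta,\qquad r_n(z_n)\ge0,\qquad
r_n(b_n)\le3/T .
\end{equation}

\begin{lemma}
\label{lem:reference}
Let $D=3+d\log(4dT^2)$. The points $b_n$ can be chosen as a function of a
summary of $O(d^6\log^6(dT/\eps))$ bits so that $\Pi_n^{1/2}\le e^{2D}$ on
$\Delta$ for all $n\le T$.
\end{lemma}

\begin{proof}
We divide time into epochs. It suffices to show that the product
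$\Pi^{1/2}$ over the current epoch is always at most $e^{2D}$, and that it is
at most $1$ when the epoch ends. For the rest of the proof all sums and
products are taken over the current epoch.

In each epoch we keep the summary of Lemma \ref{lem:summary} with
$B=36(2D+3)+1$ and $\eta=1/(2B)$. Let $\mu$ be the uniform distribution on
$\Delta$. Let $b_n$ be the barycenter of the measure $W_{n-1}^{1/4}\,d\mu$, or
$\one/d$ if this measure vanishes. The epoch ends after round $n$ if
$\sup W_n^{1/2}\le e^{-1}$.

By Lemma \ref{lem:summary} and (\ref{eq:round}), the integral
$\int W_n^{1/4}d\mu$ grows in each round by a factor of at most
$1+r_n(b_n)/4\le1+1/T$. So it never exceeds $e$. Suppose that
$S_n(u)\le B-1$, and let $\delta=1/(4dT^2)$. On the set
$(1-\delta)u+\delta\Delta$, which has $\mu$-measure $\delta^{d-1}$, each $r_i$
is within $1/(2T)$ of $r_i(u)$. On this set we therefore have $S_n\le B$ and
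\[
W_n^{1/4}\ge e^{-1}\Pi_n^{1/4}\ge e^{-1}(1-\delta)^T\Pi_n^{1/4}(u)
\ge e^{-2}\Pi_n^{1/4}(u).
\]
It follows that $\Pi_n^{1/4}(u)\le e^D$. By (\ref{eq:half}), the concave
function $F_n=\log\Pi_n^{1/2}$ satisfies
\begin{equation}
\label{eq:local}
F_n(u)\le2D-S_n(u)/36\qquad\text{whenever } S_n(u)\le B-1 .
\end{equation}

We show by induction that before each round $n$ of the epoch there is a point
$u_0$ with $S_{n-1}(u_0)\le B-1$ and $F_{n-1}(u_0)\ge-1$. This is clear at the
start. Given such a point, (\ref{eq:local}) yields
$S_{n-1}(u_0)\le36(2D+1)$. Hence $S_n(u_0)<B-1$, and also
$F_n(u_0)\ge-1-\log2$. The convex set $\{F_n\ge-2\}$ thus contains $u_0$, and
by (\ref{eq:local}) it does not meet $\{S_n=B-1\}$. Since $S_n$ is
continuous, this set lies in $\{S_n<B-1\}$.

In particular a maximizer $u^*$ of $F_n$ on $\Delta$ has $S_n(u^*)<B-1$, so
$\max F_n\le2D$. If the epoch ends, then
$\Pi_n^{1/2}(u^*)\le eW_n^{1/2}(u^*)\le1$. If it does not end, then
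$F_n(u^*)>-1$ because $W_n^{1/2}\le\Pi_n^{1/2}$, and $u^*$ serves as the next
$u_0$.
\end{proof}

We can now prove Theorem \ref{thm:memory}. Sums and products again start from
the first round. Besides the summary of Lemma \ref{lem:reference}, we keep the
summary of Lemma \ref{lem:summary} for the whole game, with
\[
B=9\bigl(4D+\log(4/\eps)\bigr),\qquad \eta=\eps/(8B).
\]
The total size is as claimed, and neither summary depends on $\pi$. Let $W_n$
be the function $W_n^1$ of the second summary, and put
$\Phi_n=\eps/4+\int W_n\,d\pi$.

Where $S_n>B$, Lemma \ref{lem:reference} and (\ref{eq:half}) give
$\Pi_n^1\le\exp(4D-B/9)=\eps/4$. Where $S_n\le B$, we have
$W_n\ge e^{-\eps/4}\Pi_n^1$. Writing $\K_n^z=\prod_{i\le n}z_i\cdot x_i$ and
using (\ref{eq:round}), we obtain
\begin{equation}
\label{eq:phi}
\Phi_n\ge e^{-\eps/4}\int\Pi_n^1\,d\pi\ge e^{-\eps/4}\,\K_n^\pi/\K_n^z .
\end{equation}
Skeptic plays
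\[
w_n=(1-\zeta)v_n+\zeta z_n,\qquad
v_n=\frac1{\Phi_{n-1}}\Bigl(\frac\eps4z_n+\int u\,W_{n-1}(u)\,\pi(du)\Bigr).
\]
Since $r_n$ is linear and $r_n(z_n)\ge0$, Lemma \ref{lem:summary} gives
$1+r_n(v_n)\ge\Phi_n/\Phi_{n-1}$. By (\ref{eq:round}),
\[
g_n\cdot w_n\ge(1-\zeta)\bigl(1+r_n(v_n)-\zeta\bigr)+\zeta
\ge(1-\zeta)\,\Phi_n/\Phi_{n-1}.
\]
We multiply over the rounds and use (\ref{eq:phi}) and $\Phi_0=1+\eps/4$. This
gives
\[
\K_n\ge\frac{(1-\zeta)^Te^{-\eps/4}}{1+\eps/4}\,\K_n^\pi
\ge(1-\eps/4)^3\,\K_n^\pi\ge(1-\eps)\,\K_n^\pi ,
\]
which is the assertion of Theorem \ref{thm:memory}.

\appendix
\section{Summary of the classical regret bounds}

The arguments here are those of Cover and Ordentlich (1996) and Ordentlich and
Cover (1998), with the dependence on $d$ made explicit. Let $T\ge d$.
Expanding the product gives
\[
\K_T^u=\sum_{i_1,\dots,i_T}\Bigl(\prod_{n=1}^Tx_{n,i_n}\Bigr)\prod_{i=1}^du_i^{n_i},
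\]
where $n_i$ counts the occurrences of $i$ among $i_1,\dots,i_T$. We have
$\prod_iu_i^{n_i}\le\prod_i(n_i/T)^{n_i}$. For the Dirichlet distribution
$\pi$ with parameter $\sigma$,
\[
\int\prod_iu_i^{n_i}\,\pi(du)
=\frac{\Gamma(d\sigma)}{\Gamma(T+d\sigma)}
\prod_i\frac{\Gamma(n_i+\sigma)}{\Gamma(\sigma)} .
\]
Stirling's formula gives
$\Gamma(n+\sigma)=n^ne^{-n}(n+1)^{\sigma-1/2}e^{O(1)}$ uniformly in $n\ge0$.
Also $\Gamma(T+d\sigma)/\Gamma(d\sigma)\le T!\binom{T+A}{A}$ with
$A=\lceil d\sigma\rceil$. Comparing $\K_T^u$ and $\K_T^\pi$ term by term, we
find that the regret of the mixture is at most
\[
\sigma d\log(T/d)+\max_{n_1+\dots+n_d=T}\Bigl(\frac12-\sigma\Bigr)
\sum_i\log(n_i+1)+O(d+\log T).
\]
Since $0\le\sum_i\log(n_i+1)\le d\log(T/d+1)$, this proves
(\ref{eq:dirichlet}).

For the lower bound let Reality play only coordinate vectors. The final
capitals of a deterministic strategy on these $d^T$ paths sum to one. Hence on
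some path
\[
e^{R_T}\ge\sum_{n_1+\dots+n_d=T}\frac{T!}{\prod_in_i!}
\prod_i\Bigl(\frac{n_i}T\Bigr)^{n_i}
\ge\binom{T+d-1}{d-1}\Bigl(\frac Td+1\Bigr)^{-d/2}e^{-O(d)} ,
\]
so that $R_T\ge\frac12d\log(T/d)-O(d+\log T)$. By Jensen's inequality the same
bound holds for the expected regret of a randomized strategy.

\begin{thebibliography}{99}

\bibitem{aw}
Alman, J. and Williams, R. (2015). Probabilistic polynomials and Hamming
nearest neighbors. \emph{Proc.\ FOCS 2015}.

\bibitem{bkw}
Blum, A., Kalai, A. and Wasserman, H. (2003). Noise-tolerant learning, the
parity problem, and the statistical query model. \emph{J. ACM}, {\bf 50},
506--519.

\bibitem{cmp}
Cohen, M.~B., Musco, C. and Pachocki, J. (2016). Online row sampling.
\emph{Proc.\ APPROX/RANDOM 2016}.

\bibitem{cover}
Cover, T.~M. (1991). Universal portfolios. \emph{Math.\ Finance}, {\bf 1},
1--29.

\bibitem{co}
Cover, T.~M. and Ordentlich, E. (1996). Universal portfolios with side
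information. \emph{IEEE Trans.\ Inform.\ Theory}, {\bf 42}, 348--363.

\bibitem{daniely}
Daniely, A. (2016). Complexity theoretic limitations on learning halfspaces.
\emph{Proc.\ STOC 2016}.

\bibitem{jog}
J\'ez\'equel, R., Ostrovskii, D.~M. and Gaillard, P. (2022). Efficient and
near-optimal online portfolio selection. arXiv:2209.13932.

\bibitem{kv}
Kalai, A. and Vempala, S. (2002). Efficient algorithms for universal
portfolios. \emph{J. Mach.\ Learn.\ Res.}, {\bf 3}, 423--440.

\bibitem{kearns}
Kearns, M. and Valiant, L. (1994). Cryptographic limitations on learning
Boolean formulae and finite automata. \emph{J. ACM}, {\bf 41}, 67--95.

\bibitem{kt}
Kumon, M. and Takemura, A. (2005). On a simple strategy weakly forcing the
strong law of large numbers in the bounded forecasting game.
arXiv:math/0508190.

\bibitem{lwz}
Luo, H., Wei, C.-Y. and Zheng, K. (2018). Efficient online portfolio with
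logarithmic regret. arXiv:1805.07430.

\bibitem{oc}
Ordentlich, E. and Cover, T.~M. (1998). The cost of achieving the best
portfolio in hindsight. \emph{Math.\ Oper.\ Res.}, {\bf 23}, 960--982.

\bibitem{regev}
Regev, O. (2009). On lattices, learning with errors, random linear codes, and
cryptography. \emph{J. ACM}, {\bf 56}, Article 34.

\bibitem{rissanen}
Rissanen, J. (1984). Universal coding, information, prediction, and
estimation. \emph{IEEE Trans.\ Inform.\ Theory}, {\bf 30}, 629--636.

\bibitem{sv}
Shafer, G. and Vovk, V. (2001). \emph{Probability and Finance: It's Only a
Game!} Wiley, New York.

\bibitem{tiegel}
Tiegel, S. (2023). Hardness of agnostically learning halfspaces from
worst-case lattice problems. \emph{Proc.\ COLT 2023}.

\bibitem{erven}
van Erven, T., van der Hoeven, D., Kot{\l}owski, W. and Koolen, W.~M. (2020).
Open problem: Fast and optimal online portfolio selection. \emph{Proc.\ COLT
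2020}, PMLR {\bf 125}, 3864--3869.

\bibitem{yu}
Yu, Y., Zhang, J., Weng, J., Guo, C. and Li, X. (2019). Collision resistant
hashing from sub-exponential learning parity with noise. \emph{Proc.\
ASIACRYPT 2019}.

\bibitem{zak}
Zimmert, J., Agarwal, N. and Kale, S. (2022). Pushing the efficiency-regret
Pareto frontier for online learning of portfolios and quantum states.
\emph{Proc.\ COLT 2022}, PMLR {\bf 178}, 182--226.

\end{thebibliography}

\end{document}
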